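\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HOS}{\mathrm{Homeo}^+(S^1)}
\newcommand{\HOZ}{\mathrm{Homeo}_\Z^+(\R)}
\newcommand{\rot}{\mathrm{rot}}
\newcommand{\rotild}{\widetilde{\mathrm{rot}}}
\newcommand{\eu}{\mathrm{eu}}
\newcommand{\tw}{\mathrm{tw}}
\newcommand{\sgn}{\mathrm{sgn}}

\title[Rigidity and the Euler class one problem]{Rigidity and the Euler class one problem for circle actions and tight contact structures}
\author{Claude}
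\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Thurston's Euler class one conjecture remains false when taut foliations are replaced by tight contact structures or by arbitrary actions on the circle. It is therefore also false for pseudo-Anosov flows and for quasigeodesic flows. It can fail for all but an arbitrarily small proportion of the classes concerned, and it fails in some finite cover of every closed hyperbolic $3$-manifold.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Euler classes and the Thurston norm}

Let $M$ be a closed hyperbolic $3$-manifold. All $3$-manifolds in this article are connected and oriented. For a compact oriented surface $S$, let $\chi_-(S)$ be the sum of $-\chi$ over the components of negative Euler characteristic. The \emph{Thurston norm} $x$ on $H_2(M;\R)$ assigns to an integral class the least value of $\chi_-$ on an embedded representative \cite{ThurstonNorm}. We give $H^2(M;\R)$ the dual norm, whose unit ball is a polytope.

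Several kinds of structure on $M$ have an Euler class in this polytope. For a representation $\pi_1M\to\HOS$, this is the Milnor--Wood inequality \cite{Milnor,Wood}. For a tight contact structure, it is a theorem of Eliashberg \cite{Eliashberg}. We will treat the two together.

\begin{definition}
A class in $H^2(M;\R)$ is \emph{realizable} if it is the real Euler class of a representation $\pi_1M\to\HOS$, or of a cooriented tight contact structure on $M$.
\end{definition}

The representation need not be faithful or smooth, and the contact structure may be positive or negative. The other standard sources of points in the polytope are special cases. A cooriented taut foliation can be approximated by tight contact structures \cite{ET,Bowden,KR}. A pseudo-Anosov or quasigeodesic flow gives an action of $\pi_1M$ on a plane, the space of lifted orbits, whose Euler class is that of the flow. This action extends to a circle at infinity \cite{CD,Fenley,Calegari,Frankel}. Finally, a circular order on $\pi_1M$ comes from an action on the circle with the same Euler class. So the Euler classes of all these objects are realizable.

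\subsection{The Euler class one problem}

The Euler class of an oriented plane field satisfies a parity condition, which leads to the next definition.

\begin{definition}
A real cohomology class of degree two is \emph{even} if it takes even integer values on all integral homology classes. A class in $H^2(M;\R)$ is \emph{admissible} if it is even and has norm one.
\end{definition}

Thurston's Euler class one conjecture \cite{ThurstonNorm} predicted that every admissible class is the Euler class of a taut foliation. Gabai proved this for the vertices of the polytope (see \cite{GY}), but the general statement is false.

\begin{theorem}[Yazdi \cite{Yazdi}, Gabai--Yazdi \cite{GY}]\label{thm:GY}
Some closed hyperbolic $3$-manifolds carry an admissible class that is not the Euler class of a taut foliation.
\end{theorem}

One may hope to save the conjecture by allowing more flexible structures. This was proposed by Yazdi; see \cite{Yazdi,SY} and the survey \cite{YazdiSurvey}.

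\begin{question}\label{q:main}
Is every admissible class the Euler class of a tight contact structure? Of an action on the circle? Of a pseudo-Anosov or quasigeodesic flow?
\end{question}

The first part is known as the Euler class one conjecture for tight contact structures. Sivek and Yazdi \cite{SY} gave evidence for it: the classes found in Theorem~\ref{thm:GY} are Euler classes of tight contact structures. In the other direction, Liu \cite{Liu} showed that every closed hyperbolic $3$-manifold has a finite cover with an admissible class that does not come from a \emph{weakly symplectically fillable} contact structure. Fillability is strictly stronger than tightness, and we know of no earlier counterexample for tight contact structures or for actions on the circle.

\subsection{Results}

We answer all parts of Question~\ref{q:main} in the negative, with the same examples. Realizable classes can even be rare.

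\begin{theorem}\label{thm:main}
For every $\varepsilon>0$, there is a closed hyperbolic $3$-manifold with first Betti number two in which the proportion of admissible classes that are realizable is less than $\varepsilon$.
\end{theorem}

Two is the least possible Betti number, by Gabai's result on vertices. The proof gives in particular a short proof of Theorem~\ref{thm:GY}, using neither the fully marked surface theorem of \cite{GY} nor Floer homology.

The failure occurs in every commensurability class. The next statement strengthens Liu's theorem.

\begin{theorem}\label{thm:virtual}
Every closed hyperbolic $3$-manifold has a finite cover carrying an admissible class that is not realizable.
\end{theorem}

Our obstruction also reaches into the interior of the polytope, where it produces arbitrarily long gaps.

\begin{theorem}\label{thm:gap}
For every integer $d\geq2$, there is a closed hyperbolic $3$-manifold $M$ with $H_2(M;\Z)\cong\Z$, generated by a class $y$ of norm $2d(d+1)$, such that no realizable class $a$ satisfies $x(y)-d<\langle a,y\rangle<x(y)$.
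\end{theorem}

\subsection{Method of proof and plan of the article}

Our argument has a parallel in the work of Mann and Wolff \cite{MW} on rigid actions of surface groups on the circle. They cut the surface along simple closed curves and show that rigidity locks the rotation numbers of these curves. Relative Euler numbers then carry this information from one piece of the surface to the next \cite[\S3.4]{MW}. We do not need their main theorem. Here a similar mechanism operates on a branched surface, where a curve locked by one subsurface also bounds others.

\smallskip
\noindent\textit{Step 1: locking a rotation number.}
Here is the simplest case. Take surfaces $P_1,P_2,P_3$ of genus one with respectively one, three and three boundary circles, and glue all seven circles to a single circle $c$. We call such a complex a \emph{book}. Suppose that an action of its fundamental group has maximal Euler number on the closed surface $P_2-P_3$. That surface group then acts rigidly, by Matsumoto's theorem \cite{Matsumoto}, and $c$ has a fixed point. So the relative Euler number of $P_1$ is an integer. It follows that the Euler number of the primitive cycle $P_2-3P_1$ is determined modulo $3$, a constraint which the norm does not see.

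We prove a quantitative version, in which the Euler number need only be close to maximal. It follows from an inequality going back to Eisenbud, Hirsch and Neumann \cite{EHN}, which we derive with the domination order used in \cite[\S5.1]{MW}.

\smallskip
\noindent\textit{Step 2: locking a Legendrian knot.}
For a tight contact structure, the role of the fixed point is played by a Legendrian representative of $c$ whose twisting is maximal among the nonpositive values. Convex surface theory then gives the same arithmetic constraint. Maximizing the twisting in order to exclude bypasses is a standard device; see \cite{Honda,EH,HKM}.

\smallskip
\noindent\textit{Step 3: from books to $3$-manifolds.}
We embed any book in a closed hyperbolic $3$-manifold without changing the second homology or its norm. This gives Theorems~\ref{thm:main} and~\ref{thm:gap}. For Theorem~\ref{thm:virtual}, we find a suitable book as a retract of a finite cover, following Sun's approach to virtual homological torsion \cite{Sun}.

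\smallskip
Section~\ref{sec:prelim} sets up books and recalls the facts that we need about Euler numbers and convex surfaces. Steps 1 and 2 occupy Sections~\ref{sec:circle} and~\ref{sec:contact}. Step 3 is carried out in Sections~\ref{sec:closed} and~\ref{sec:virtual}, and the latter ends with some questions.

\section{Preliminaries}\label{sec:prelim}

\subsection{Books}

\begin{definition}
A \emph{book} is a connected $2$-complex $K$ made of finitely many oriented circles, the \emph{bindings}, and finitely many surfaces $P_1,\dots,P_n$, the \emph{pages}. Each page is compact, connected and oriented, with positive genus and nonempty boundary. Each boundary circle of a page is attached to a binding by a homeomorphism, and each binding receives at least three circles.
\end{definition}

Several boundary circles of one page may be attached to the same binding. A \emph{thickening} of $K$ is an oriented $3$-manifold $N$ obtained by taking a solid torus for each binding and attaching the products $P_i\times[-1,1]$ along disjoint longitudinal annuli, in any cyclic order. It is a book of $I$-bundles with spine $K$. We say that $K$ is \emph{embedded} in a $3$-manifold if that manifold contains a thickening of $K$. The pages then give a framing of each binding.

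The group $H_2(K;\Z)$ consists of the integer combinations $y=\sum y_iP_i$ with zero boundary. We call them \emph{cycles}. Put
\[
r_i=-\chi(P_i)\geq 1,\qquad \|y\|=\sum_i r_i|y_i|.
\]
The same formula defines a norm on $H_2(K;\R)$.

Given a cycle $y$, take $|y_i|$ copies of each page $P_i$, oriented according to the sign of $y_i$. Among their boundary circles that lie on a binding $c$, as many agree with the orientation of $c$ as disagree. We write $m_c(y)$ for this common number, the number of sheets of $y$ through $c$.

A vector $z\in\R^n$ defines a class $[z]\in H^2(K;\R)$ by $\langle[z],y\rangle=\sum z_iy_i$. By the Hahn--Banach theorem, the unit ball of the norm dual to $\|\cdot\|$ is the image of the box
\[
B=[-r_1,r_1]\times\dots\times[-r_n,r_n].
\]

\begin{definition}
A class in $H^2(K;\R)$ is \emph{quantized} if it equals $[z]$ for some $z\in B\cap\Z^n$.
\end{definition}

All our examples rest on the fact that a lattice point in the image of a box need not be the image of a lattice point of the box.

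\begin{lemma}\label{lem:book}
Let $N$ be a thickening of a book $K$.
\begin{enumerate}
\item The complex $K$ is aspherical and $\pi_1K$ contains no $\Z^2$. The manifold $N$ is irreducible, and the components of $\partial N$ are incompressible, of negative Euler characteristic.
\item Each cycle $y$ is represented by a closed embedded surface $S_y\subset N$ with $\chi_-(S_y)=-\chi(S_y)=\|y\|$.
\item If $z$ is a vertex of $B$, then $[z]$ is even.
\end{enumerate}
\end{lemma}

\begin{proof}
Give the pages hyperbolic metrics with geodesic boundary circles of length one. Then $K$ is locally $\mathrm{CAT}(-1)$, which proves the first sentence. The manifold $N$ is irreducible because it is a union of handlebodies along incompressible annuli. A component of $\partial N$ consists of copies of pages joined by annuli. Once the annuli are collapsed, it maps to $K$ by a local isometric embedding, so it is $\pi_1$-injective.

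For (2), take $|y_i|$ parallel copies of $P_i$ in $P_i\times[-1,1]$, suitably oriented. They meet the boundary of a meridian disc of a binding $c$ in $m_c(y)$ positive points and $m_c(y)$ negative points. Join the positive points to the negative ones by disjoint arcs in the disc, and multiply these arcs by $S^1$. This closes up the surface.

In particular $\|y\|$ is even. If $z$ is a vertex of $B$, then $\sum z_iy_i\equiv\|y\|\pmod 2$, which gives (3).
\end{proof}

\subsection{Rotation numbers and relative Euler numbers}

We refer to \cite{Ghys} and \cite[\S2]{MW} for this material. Let $\HOZ$ be the group of lifts to $\R$ of elements of $\HOS$. Write $\rotild\colon\HOZ\to\R$ for the translation number and $\rot\colon\HOS\to\R/\Z$ for the rotation number. The translation number is homogeneous and invariant under conjugation, and it satisfies $|\rotild(fg)-\rotild(f)-\rotild(g)|\leq1$. Hence a commutator has translation number at most $1$, and
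\begin{equation}\label{eq:comm}
\rotild(w)\leq 2h-1\quad\text{if $w$ is a product of $h\geq1$ commutators.}
\end{equation}

Let $P$ be a compact connected oriented surface of genus $h$ with $b\geq1$ boundary circles. Its fundamental group is free, and the oriented boundary circles are represented by elements $c_1,\dots,c_b$ whose product is a product of $h$ commutators. A representation $\rho\colon\pi_1P\to\HOS$ lifts to a representation $\tilde\rho$ in $\HOZ$, and its \emph{relative Euler number} is
\[
\eu_P(\rho)=\sum_{j=1}^b\rotild(\tilde\rho(c_j)).
\]
This real number does not depend on the lift, and it changes sign with the orientation of $P$. It is additive under gluing along boundary circles. When the result of the gluing is closed, the sum is the usual Euler number; see \cite[\S4.3]{BIW}. (The overall sign convention is immaterial, since conjugating by a reflection negates the Euler class.)

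Now let $K$ be a book and let $\rho\colon\pi_1K\to\HOS$ have real Euler class $e(\rho)$. Additivity, applied to the surfaces $S_y$, gives
\begin{equation}\label{eq:euler}
e(\rho)=[z],\qquad\text{where } z_i=\eu_{P_i}(\rho).
\end{equation}

\subsection{Convex surfaces}\label{ssec:convex}

Let $\xi$ be a cooriented tight contact structure on a $3$-manifold, oriented so that $\xi$ is positive. For a framed Legendrian knot $c$, let $\tw(c)\in\Z$ be the twisting of $\xi$ along $c$ relative to the framing. Every link is isotopic to a Legendrian link, and stabilizing a component lowers its twisting by one.

Let $P$ be a compact, connected, oriented, embedded surface of positive genus with Legendrian boundary. Assume that every boundary circle has $\tw\leq0$ for the framing given by $P$. We use the following standard results of Giroux, Kanda and Honda \cite{Giroux,Kanda,Honda}; see \cite[\S\S3--4]{Honda} and \cite[\S2]{EH}.
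\begin{enumerate}
\item[(C1)] After a $C^0$-small isotopy fixing its boundary, $P$ is convex. Its dividing set $\Gamma$ is a properly embedded $1$-manifold that splits $P$ into subsurfaces $P_+$ and $P_-$ with $P_+\cap P_-=\Gamma$. A boundary circle $c$ meets $\Gamma$ in $-2\,\tw(c)$ points.
\item[(C2)] No closed component of $\Gamma$ bounds a disc in $P$.
\item[(C3)] The Euler number of $\xi|_P$, relative to a nonzero vector field tangent to $\partial P$, is $\chi(P_+)-\chi(P_-)$.
\item[(C4)] Suppose that a component of $P_+$ or $P_-$ is a \emph{half-disc}, that is, a disc bounded by one arc of $\Gamma$ and one arc of a boundary circle $c$. Then $c$ destabilizes. More precisely, after an isotopy of $P$ that fixes $\partial P$ and stays in a small neighborhood of $P$, there is a Legendrian curve in $P$, parallel to $c$, with twisting $\tw(c)+1$.
\end{enumerate}
The curve in (C4) is obtained by pushing $c$ past the half-disc and applying Legendrian realization. If the arc is all of $\Gamma$, one first creates further dividing curves by folding along a nonseparating curve.

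\section{Actions of book groups}\label{sec:circle}

The goal of this section is the following statement.

\begin{theorem}\label{thm:circle}
Let $K$ be a book and let $\rho\colon\pi_1K\to\HOS$ be a representation. Suppose that some cycle $y$ satisfies
\[
\|y\|-\langle e(\rho),y\rangle<m_c(y)\quad\text{for every binding }c.
\]
Then every binding has rotation number zero, and $e(\rho)$ is quantized.
\end{theorem}

\subsection{The cost of a rotation}

For $\theta$ in $\R$ or $\R/\Z$, let $\{\theta\}\in[0,1)$ be its fractional part. The next lemma says how much Euler number is lost when a boundary circle has no fixed point; compare \cite{EHN}.

\begin{lemma}\label{lem:cost}
Let $P$ have genus $h\geq1$ and oriented boundary circles $c_1,\dots,c_b$, with $b\geq1$. Every representation $\rho\colon\pi_1P\to\HOS$ satisfies
\[
-\chi(P)-\eu_P(\rho)\ \geq\ \sum_{j=1}^b\{-\rot(\rho(c_j))\}.
\]
\end{lemma}

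\begin{proof}
Put $g_j=\tilde\rho(c_j)$, and write $\rotild(g_j)=k_j+\theta_j$ with $k_j\in\Z$ and $\theta_j\in(0,1]$. Since $\rotild(g_j)>k_j$, the map $g_j$ dominates the translation by $k_j$: we have $g_j(t)>t+k_j$ for all $t\in\R$. So the product $w=g_1\cdots g_b$ satisfies $w(t)>t+k$ for all $t$, where $k=\sum k_j$. As $w(t)-t$ is continuous and periodic, $\rotild(w)>k$. By \eqref{eq:comm}, the integer $k$ is at most $2h-2$. Therefore
\[
-\chi(P)-\eu_P(\rho)=(2h-2-k)+\sum_j(1-\theta_j)\geq\sum_j(1-\theta_j),
\]
and $1-\theta_j=\{-\rot(\rho(c_j))\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:circle}]
Let $z_i=\eu_{P_i}(\rho)$, and let $\theta_c=\rot(\rho(c))$ for each binding $c$. Lemma~\ref{lem:cost}, applied to both orientations of each page, shows that $z\in B$.

Now apply the lemma to $|y_i|$ copies of each page, oriented according to the sign of $y_i$, and add up. Each binding $c$ occurs $m_c(y)$ times with each orientation. Using \eqref{eq:euler}, we get
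\[
\|y\|-\langle e(\rho),y\rangle\ \geq\ \sum_c m_c(y)\bigl(\{\theta_c\}+\{-\theta_c\}\bigr)=\sum_{c\,:\,\theta_c\neq0}m_c(y).
\]
The hypothesis forces every $\theta_c$ to vanish. Each $z_i$ is then a sum of integer translation numbers, so $z\in B\cap\Z^n$.
\end{proof}

\subsection{Gluing actions}

Theorem~\ref{thm:circle} has a converse, which we will use to compute Thurston norms.

\begin{proposition}\label{prop:converse}
Every quantized class is the real Euler class of a representation $\pi_1K\to\HOS$.
\end{proposition}

\begin{proof}
A pair of pants has representations in $\mathrm{PSL}(2,\R)$ with hyperbolic boundary holonomies and with any relative Euler number in $\{-1,0,1\}$. For $\pm1$, take the holonomy of a hyperbolic structure with geodesic boundary, with either orientation. For $0$, send the boundary circles to $g$, $g$ and $g^{-2}$, with $g$ hyperbolic.

Let $z\in B\cap\Z^n$. Cut $P_i$ into $r_i$ pairs of pants, and give them representations of this kind whose relative Euler numbers add up to $z_i$. Assign a hyperbolic holonomy to each binding as well. Any two hyperbolic elements are conjugate in $\HOS$, so the corresponding flat circle bundles can be glued into a flat circle bundle over $K$. The gluing is unique only up to the bending deformations of \cite{MW}, but by \eqref{eq:euler} every choice has Euler class $[z]$.
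\end{proof}

\begin{corollary}\label{cor:norm}
If a map from a closed oriented surface $S$ to $K$ represents the cycle $y$, then $\chi_-(S)\geq\|y\|$.
\end{corollary}

\begin{proof}
Take an action with Euler class $[z]$, where $z_i=\sgn(y_i)\,r_i$. Its Euler number on $S$ is $\|y\|$, and the Milnor--Wood inequality applies.
\end{proof}

\section{Books in tight contact manifolds}\label{sec:contact}

For contact structures the conclusion of Theorem~\ref{thm:circle} about the Euler class holds with no numerical hypothesis.

\begin{theorem}\label{thm:contact}
Let $K$ be a book embedded in a closed $3$-manifold $M$, and let $\xi$ be a cooriented tight contact structure on $M$. Then the restriction of $e(\xi)$ to $K$ is quantized.
\end{theorem}

\begin{proof}
The statement does not involve the orientation of $M$, so we may assume that $\xi$ is positive.

\smallskip
\noindent\textit{Step 1: placing the bindings.}
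Let $L$ be the link of bindings, framed by the pages. Consider the framed Legendrian links that are smoothly isotopic to $L$ and whose components all have $\tw\leq0$. There are such links, by stabilization. Choose one for which the sum of the twisting numbers is largest. After an ambient isotopy of $K$, we may assume that it is $L$ itself.

Let $c$ be a binding and put $k=-\tw(c)$. By the Legendrian neighborhood theorem, $c$ is the core of a solid torus $V_c=D\times\R/\Z$, where $D$ is a small disc about the origin of the $(u,v)$-plane, on which $\xi$ is the kernel of
\[
\cos(2\pi kt)\,du-\sin(2\pi kt)\,dv\quad\text{if }k\geq1,\qquad dv-u\,dt\quad\text{if }k=0.
\]
In both models, all the circles $\{(0,v)\}\times\R/\Z$ are Legendrian, with twisting $-k$ for the product framing. In particular the product framing of $c$ is the framing by the pages. We take the $V_c$ pairwise disjoint. By uniqueness of framed tubular neighborhoods, a further isotopy of $K$ arranges that $K\cap V_c$ is the product of $\R/\Z$ with a finite union of radii of $D$.

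On $V=\bigcup_cV_c$ there is a nowhere zero section $\sigma$ of $\xi$ equal to $\partial_t$ along $\{u=0\}$. Indeed, we can take $\partial_t$ in the first model and $\partial_t+u\,\partial_v$ in the second. Let $e(\xi,\sigma)\in H^2(M,V;\Z)$ be the relative Euler class, and set
\[
z_i=\langle e(\xi,\sigma),[P_i]\rangle\in\Z .
\]
Then $e(\xi)|_K=[z]$. It remains to prove that $|z_i|\leq r_i$.

\smallskip
\noindent\textit{Step 2: separating the pages.}
In each disc $D$, replace the radii by pairwise disjoint arcs that have the same ends on $\partial D$ and end at distinct interior points of the segment $\{u=0\}$. Multiplying by $\R/\Z$, we replace the pages by pairwise disjoint embedded surfaces $P_i'$, with $[P_i']=[P_i]$ in $H_2(M,V;\Z)$. Each boundary circle of $P'_i$ lying in $V_c$ is Legendrian and tangent to $\sigma$, and has twisting $\tw(c)\leq0$ relative to $P_i'$.

Fix $i$, write $P=P_i'$, and make $P$ convex using (C1), keeping it disjoint from the other surfaces. We claim that no component of $P_+$ or $P_-$ is a half-disc.

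Suppose that there is one, along a boundary circle $c'\subset V_c$. Then $c'$ meets the dividing set, so $\tw(c)\leq-1$. For every binding other than $c$, select one of the boundary circles lying in its solid torus. Together with $c'$, these circles form a framed link isotopic to $L$, with the same twisting numbers. By (C4), we can replace $c'$ by a Legendrian curve parallel to it in $P$, with twisting $\tw(c)+1\leq0$. The annulus between the two curves misses the other selected circles, so the framed isotopy class of the link does not change. This contradicts the choice made in Step 1, and proves the claim.

\smallskip
\noindent\textit{Step 3: counting.}
For a component $R$ of $P_+$ or $P_-$, let $\nu(R)$ be the number of arc components of the dividing set in $\partial R$. We have $\chi(R)-\nu(R)/2\leq0$. Indeed, this could only fail for a disc with $\nu=0$ or $\nu=1$, and these are excluded by (C2) and by the claim.

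Let $\nu$ be the total number of arcs in the dividing set. Each arc borders exactly one component of $P_+$ and one of $P_-$, so both numbers
\[
\alpha_\pm=\chi(P_\pm)-\nu/2
\]
are nonpositive. Their sum is $\chi(P)=-r_i$. By (C3), their difference is $z_i$. Hence $|z_i|\leq r_i$.
\end{proof}

Together, Theorems~\ref{thm:circle} and~\ref{thm:contact} give the obstruction used in the rest of the article.

\begin{corollary}\label{cor:obstruction}
Let $K$ be a book embedded in a closed hyperbolic $3$-manifold $M$, and let $a\in H^2(M;\R)$ be realizable. If some cycle $y$ of $K$ satisfies $\|y\|-\langle a,y\rangle<m_c(y)$ for every binding $c$, then $a|_K$ is quantized.
\end{corollary}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:gap}}\label{sec:closed}

\subsection{Closing up a book}

\begin{proposition}\label{prop:closing}
Every book $K$ embeds in a closed hyperbolic $3$-manifold $M$ in such a way that $H_2(K;\Z)\to H_2(M;\Z)$ is an isomorphism taking $\|\cdot\|$ to the Thurston norm.
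\end{proposition}

We use Thurston's theorems on the hyperbolization of Haken manifolds and on hyperbolic Dehn filling \cite{ThurstonBull}, and the following two results. A compact manifold is called hyperbolic here if its interior has a complete hyperbolic metric of finite volume.

\begin{theorem}[Myers {\cite[Theorem~1.1]{Myers}}]\label{thm:myers}
Let $N$ be a compact $3$-manifold with no sphere in its boundary. Every nonempty link in $N$ is homotopic to a link whose exterior is irreducible, has incompressible boundary, and contains no incompressible torus or properly embedded incompressible annulus other than boundary-parallel ones.
\end{theorem}

\begin{theorem}[Gabai {\cite[Corollary~2.4]{Gabai}}]\label{thm:gabai}
Let $E$ be a compact hyperbolic $3$-manifold, let $T$ be a boundary torus, and let $S$ be a closed surface that is norm-minimizing in $H_2(E,\partial E)$. Then $S$ remains norm-minimizing after Dehn filling along $T$, for all slopes but at most one.
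\end{theorem}

\begin{proof}[Proof of Proposition~\ref{prop:closing}]
Let $N$ be a thickening of $K$, and let $DN=N\cup N'$ be its double. There is a retraction $f\colon DN\to K$. Choose a link $J\subset N'$ whose components generate $H_1(N';\Z)$ and whose exterior $E'$ in $N'$ is as in Theorem~\ref{thm:myers}. Let $E=N\cup E'$ be the exterior of $J$ in $DN$. We establish three properties of $E$.

\smallskip
\noindent(a) \textit{The manifold $E$ is hyperbolic.}
By Lemma~\ref{lem:book}, it is a union of two irreducible manifolds along an incompressible surface, so it is irreducible and Haken. Let $T$ be an incompressible torus meeting $\partial N$ minimally. If the intersection were nonempty, $T\cap E'$ would contain an incompressible annulus. This annulus would be boundary-parallel, and the intersection could be reduced. As $\pi_1N$ contains no $\Z^2$, the torus lies in $E'$, and so it is parallel to a component of $\partial E$. Finally, $E$ is not Seifert fibered, since it has nonempty boundary and contains a closed incompressible surface of genus at least two.

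\smallskip
\noindent(b) \textit{The group $H_2(E;\Z)$ is the direct sum of $H_2(K;\Z)$ and the subgroup generated by the boundary tori.}
By the exact sequence of the pair $(DN,E)$, the boundary tori generate the kernel of $H_2(E)\to H_2(DN)$. The image consists of the classes having zero intersection with every component of $J$. By the choice of $J$, these are the classes that vanish in $H_2(DN,N)\cong H^1(N')$, that is, those coming from $H_2(N)$. Moreover $H_2(N)=H_2(K)$ injects into $H_2(DN)$, because of the retraction.

\smallskip
\noindent(c) \textit{Every surface $S_y$ is norm-minimizing in $H_2(E,\partial E)$.}
Let $S$ be a properly embedded surface in the same class. Its boundary is null-homologous in each boundary torus. We can therefore cap it off with discs and annuli, without increasing $\chi_-$. The resulting closed surface represents $y$ up to boundary tori, so its image under $f$ represents $y$. Corollary~\ref{cor:norm} gives $\chi_-(S)\geq\|y\|$.

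\smallskip
The space $H_2(K;\R)$ is a finite union of convex cones with nonempty interior on which $\|\cdot\|$ is linear. Choose a nonzero cycle in the interior of each cone, and let $Y$ be the finite set so obtained.

We now fill the boundary tori one at a time, preserving (a), (b), and (c) for $y\in Y$. Let $E_1$ be the current manifold and $T$ a boundary torus. All but finitely many slopes on $T$ preserve (a), by the hyperbolic Dehn filling theorem, and preserve (c) for $y\in Y$, by Theorem~\ref{thm:gabai}. The kernel of $H_1(\partial E_1;\Q)\to H_1(E_1;\Q)$ is isotropic, so all slopes on $T$ but at most one have infinite order in $H_1(E_1)$. If $E_2$ is the filling along such a slope, the exact sequence of the pair gives $H_2(E_2)=H_2(E_1)/\langle[T]\rangle$, and (b) is preserved.

At the end we have a closed hyperbolic manifold $M\supset N$ with $H_2(M;\Z)=H_2(K;\Z)$. Its Thurston norm satisfies $x\leq\|\cdot\|$, by Lemma~\ref{lem:book}, with equality on $Y$. On each of our cones, $\|\cdot\|-x$ is concave and nonnegative and vanishes at an interior point. Hence it vanishes identically.
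\end{proof}

\subsection{Books with one binding}

Given positive integers $d_1,\dots,d_n$ with sum at least three, let $K(d_1,\dots,d_n)$ be the following book. It has one binding $c$. The page $P_i$ has genus one and $d_i$ boundary circles, all attached to $c$ preserving orientation. Thus $r_i=d_i$, the cycles are given by $\sum d_iy_i=0$, and
\[
H^2(K;\R)=\R^n/\R\,(d_1,\dots,d_n).
\]
Let $M(d_1,\dots,d_n)$ be a manifold provided by Proposition~\ref{prop:closing} for this book. Its first Betti number is $n-1$, and we identify its second real cohomology with that of the book.

\begin{lemma}\label{lem:sphere}
The classes of norm one in $M(d_1,\dots,d_n)$ are the classes $[z]$, with $z\in B$, such that $z_i=d_i$ and $z_j=-d_j$ for some $i,j$. Such a class has only one representative $z$ in $B$. If the class is realizable, then $z\in\Z^n$.
\end{lemma}

\begin{proof}
For $z\in B$, the class $[z]$ has norm one if and only if $\sum z_iy_i=\|y\|$ for some nonzero $y\in H_2(K;\R)$. This equality means that $z_i=\sgn(y_i)\,d_i$ whenever $y_i\neq0$. Since $y$ has coordinates of both signs, the stated condition is necessary. It is also sufficient, as we see by taking $y=d_jP_i-d_iP_j$.

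If $z+\lambda(d_1,\dots,d_n)$ is also in $B$, then its $i$-th coordinate gives $\lambda\leq0$ and its $j$-th coordinate gives $\lambda\geq0$. This proves uniqueness. Finally, the cycle $y$ just defined has $\|y\|-\langle[z],y\rangle=0<m_c(y)$. So if $[z]$ is realizable, it is quantized by Corollary~\ref{cor:obstruction}, and $z\in\Z^n$ by uniqueness.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $q_1,q_2,q_3$ be pairwise coprime odd positive integers. Put $q=q_1q_2q_3$ and $d_i=q/q_i$, and let $M=M(d_1,d_2,d_3)$. By Lemma~\ref{lem:sphere}, the unit sphere of $H^2(M;\R)$ is a hexagon. It has one edge for each ordering $(i,j,k)$ of the indices, given by
\[
z_i=d_i,\qquad z_j=-d_j,\qquad z_k=d_k-s,\qquad 0\leq s\leq2d_k .
\]

We first count the even classes on this edge. The class at $s=0$ is even, by Lemma~\ref{lem:book}. So the class with parameter $s$ is even if and only if $sy_k\in2\Z$ for every cycle $y$. Now $q_k$ divides $d_i$ and $d_j$ and is prime to $d_k$, so it divides $y_k$ for every cycle. The value $y_k=q_k$ is attained by the cycle $q_kP_k-q_iP_i$. Hence the even classes are those with $s\in(2/q_k)\Z$, and there are $q+1$ of them. Each vertex lies on two edges, so $M$ has exactly $6q$ admissible classes.

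If one of these classes is realizable, then $s$ is an integer, by Lemma~\ref{lem:sphere}. As $q_k$ is odd, $s$ is then even, which leaves $d_k+1$ possibilities on the edge. So at most $2(d_1+d_2+d_3)$ admissible classes are realizable, and their proportion is at most
\[
\frac13\left(\frac1{q_1}+\frac1{q_2}+\frac1{q_3}\right).
\]
It suffices to take three distinct odd primes larger than $1/\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Let $M=M(d,d+1)$. Its second homology is generated by $y=(d+1)P_1-dP_2$, for which $x(y)=2d(d+1)$ and $m_c(y)=d(d+1)$. Let $a$ be realizable, and suppose that $\delta=x(y)-\langle a,y\rangle$ is less than $d(d+1)$. By Corollary~\ref{cor:obstruction}, $a=[z]$ with $z\in B\cap\Z^2$. Therefore
\[
\delta=(d+1)(d-z_1)+d\,(d+1+z_2)
\]
is a combination of $d+1$ and $d$ with nonnegative integer coefficients. In particular $\delta=0$ or $\delta\geq d$.
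\end{proof}

\section{Proof of Theorem~\ref{thm:virtual} and final remarks}\label{sec:virtual}

\subsection{Proof of Theorem~\ref{thm:virtual}}

Fix a closed hyperbolic $3$-manifold $M$. We can no longer choose the pages freely, and we take them from the main construction of \cite{Sun}, which is based on the surfaces of Kahn and Markovic.

\begin{theorem}[Sun \cite{Sun}]\label{thm:sun}
For every $n\geq2$, there is a compact connected oriented surface $W$, of positive genus and with nonempty boundary, with the following property. The complex $X_n$ obtained from $W$ by taking the quotient of each boundary circle by a rotation of order $n$ admits a $\pi_1$-injective map to $M$.
\end{theorem}

Take $n=9$, and put $r=-\chi(W)$. We define a book $K$ with nine pages. Its bindings are the circles of four disjoint copies $L_0,L_1,L_2,L_3$ of $\partial W$. Let
\[
\mathcal I=\bigl\{\{0,1\},\{0,2\},\{0,3\},\{1,2,3\}\bigr\}.
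\]
Since $W$ has positive genus, it has a connected cyclic cover of any given degree that is trivial over $\partial W$. For each $I\in\mathcal I$, take two copies $P_I$ and $P_I'$ of such a cover of degree $|I|$. The boundary of each consists of $|I|$ copies of $\partial W$, which we identify with the $L_i$ for $i\in I$. The ninth page $F$ is a copy of $W$ attached to $L_0$.

Define $a=[z]\in H^2(K;\R)$ by
\[
z_{P_I}=|I|\,r,\qquad z_{P'_I}=-|I|\,r,\qquad z_F=r-\tfrac23,
\]
and let $y_0=\sum_I(P_I-P_I')$. Then $z\in B$, we have $\langle a,y_0\rangle=\|y_0\|$, and $m_c(y_0)>0$ for every binding $c$.

\begin{lemma}\label{lem:class}
The class $a$ is even and is not quantized.
\end{lemma}

\begin{proof}
Give weight $1$ to $L_0$ and weight $-1$ to each of $L_1,L_2,L_3$. The boundary of $F$ has total weight $1$, and the boundary of every other page has total weight $0$ or $-3$. So the coefficient of $F$ in any cycle is divisible by $3$. The vector $z$ differs from a vertex of $B$ by $2/3$ in the coordinate of $F$, so $a$ is even by Lemma~\ref{lem:book}.

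Suppose that $a=[z']$ with $z'\in B$. The equality $\langle a,y_0\rangle=\|y_0\|$ forces $z'$ to agree with $z$ on all the pages $P_I$ and $P_I'$. Evaluating on the cycle
\[
3F-P_{\{0,1\}}-P_{\{0,2\}}-P_{\{0,3\}}+P_{\{1,2,3\}}
\]
then gives $z'_F=z_F$, which is not an integer.
\end{proof}

\begin{lemma}\label{lem:retract}
The book $K$ embeds in a finite cover $M'$ of $M$, and there is a map $f\colon M'\to K$ whose restriction to $K$ is homotopic to the identity.
\end{lemma}

\begin{proof}
Let $Y$ be the union of nine copies of $W$ along their common boundary. It is a ninefold cover of $X_9$, trivial over the interior of $W$ and connected over each singular circle. Map $K$ to $Y$ by sending each $L_i$ to $\partial W$ and the nine pages to the nine different copies of $W$, by the covering maps. A hyperbolic metric on $W$ with geodesic boundary makes both complexes locally $\mathrm{CAT}(-1)$, and our map is a local isometric embedding. So it is $\pi_1$-injective. By Theorem~\ref{thm:sun}, $\pi_1K$ is isomorphic to a subgroup $G$ of $\pi_1M$.

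By Lemma~\ref{lem:book}, $G$ is the fundamental group of a compact irreducible manifold $N_0$ with incompressible boundary, namely a thickening of $K$. In particular $G$ is freely indecomposable. Such a subgroup of $\pi_1M$ is either quasiconvex or a closed surface group, by the tameness and covering theorems \cite{Bonahon,Canary}. Since $H_2(G;\Z)$ has rank greater than one, $G$ is quasiconvex.

Let $N$ be an irreducible compact core of $\mathbb H^3/G$. We check that $N$ is again a thickening of $K$; this is well known, see \cite{CM}. Its boundary is incompressible, since $G$ is freely indecomposable and not cyclic. By Johannson's theorem \cite{Johannson}, a homotopy equivalence $N_0\to N$ can be deformed so that it restricts to a homotopy equivalence between the characteristic submanifolds and to a homeomorphism between the closures of their complements. Each binding receives at least three circles. So the characteristic submanifold of $N_0$ consists of its solid tori and its thickened pages, separated by thickened annuli.

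A piece of $N$ corresponding to a solid torus has infinite cyclic fundamental group, generated by the core of any of its frontier annuli. It is therefore a solid torus, and these annuli are longitudinal. A piece corresponding to a page has nonabelian free fundamental group, so it is an $I$-bundle. Its base receives a homotopy equivalence from the page that is a homeomorphism on the boundary, and such a map is homotopic to a homeomorphism. Thus $N$ is a thickening of $K$, possibly with other cyclic orders than $N_0$.

By the theorems of Agol \cite{Agol} and Haglund--Wise \cite{HW}, every quasiconvex subgroup of $\pi_1M$ is separable and is a retract of a subgroup of finite index. By separability and Scott's criterion \cite{Scott}, $N$ embeds in the finite cover associated to some subgroup containing $G$. Intersect this subgroup with one of finite index that retracts onto $G$, and let $M'$ be the corresponding cover. Then $N$ embeds in $M'$. As $K$ is aspherical, the retraction $\pi_1M'\to G$ is induced by a map $f$ as required.
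\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:virtual}]
Let $a'=f^*a\in H^2(M';\R)$. It is even, because $a$ is. For any closed oriented surface $S$ in $M'$, Corollary~\ref{cor:norm} gives
\[
|\langle a',[S]\rangle|\leq\|f_*[S]\|\leq\chi_-(S).
\]
Both inequalities are equalities for the embedded surface $S_{y_0}$. So $a'$ has norm one and is admissible. If it were realizable, Corollary~\ref{cor:obstruction} applied to $y_0$ would show that $a'|_K=a$ is quantized. This contradicts Lemma~\ref{lem:class}.
\end{proof}

\subsection{Remarks and questions}

\subsubsection{Other Betti numbers}
Counterexamples exist with any first Betti number $b\geq2$. In $M(1,3,\dots,3)$, with $b+1$ pages, take $z=(\frac13,-3,3,\dots,3)$. The coefficient of $P_1$ in any cycle is divisible by $3$, so $[z]$ is even by Lemma~\ref{lem:book}. By Lemma~\ref{lem:sphere}, it has norm one and is not realizable. The case $b=2$ is the example of the introduction.

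\subsubsection{Further covers}
Our obstruction can disappear in a finite cover. For the book of Lemma~\ref{lem:class}, intersection modulo $3$ with a nonseparating curve of $F$ defines a triple cover. The preimage of $F$ is a single page, on which the pullback of $z$ takes the integer value $3r-2$. So the pullback of $a$ is quantized. By Proposition~\ref{prop:converse}, the class $a'$ becomes the Euler class of an action on the circle in a triple cover of $M'$. Our results thus leave open Yazdi's virtual form of the conjecture \cite{Yazdi}, studied by Liu in \cite{LiuVirtual}. We do not know the answer even to the following weaker version.

\begin{question}
Does every admissible class become realizable in some finite cover?
\end{question}

\subsubsection{How few classes can be realized?}
In Theorem~\ref{thm:main}, the number of admissible classes that escape the obstruction grows as their proportion shrinks. One may ask whether Gabai's result is the best possible in a stronger sense.

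\begin{question}
Are there closed hyperbolic $3$-manifolds with arbitrarily many admissible classes besides the vertices of the polytope, none of them realizable?
\end{question}

\end{document}
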